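\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{An optimal growth theorem in $\mathrm{SL}_2(\mathbb{F}_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11B30, 20G40, 52C10}

\begin{document}

\begin{abstract}
Let $A$ be a symmetric generating set of $\SL_2(\F_p)$, $p$ a prime. We show that $|A^4|\geq c\min(|A|^{3/2},p^3)$, where $c>0$ is an absolute constant, and that the exponent $\frac32$ is best possible. For triple products we obtain $|A^3|\geq c|A|^{11/8}$ when $|A|\leq p^2$; the previous exponent was $\frac{21}{20}$. The proof rests on a theorem of Beck type in projective three-space.

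We deduce that every connected Cayley graph of $\SL_2(\F_p)$ has diameter $O((\log p)^{3.11})$.
\end{abstract}
\maketitle

\section{Introduction}

In 2008 Helfgott \cite{H} proved that generating sets of $\SL_2(\F_p)$ grow under multiplication: such a set $A$ satisfies $|A^3|\geq c|A|^{1+\delta}$ unless it is already nearly as large as the group. (Here $A^k$ is the set of products of $k$ elements of $A$, and $A$ is called symmetric if $A=A^{-1}$. The letters $c,C$ stand for positive absolute constants.) This theorem is the basis of the expansion theorem of Bourgain and Gamburd \cite{BG}. It was extended to the simple groups of Lie type of bounded rank in \cite{BGT} and \cite{PS}. The true rate of growth has remained unknown even in $\SL_2(\F_p)$.

We determine the best exponent for products of four elements.

\begin{theorem}\label{growth}
Let $A$ be a symmetric generating set of $\SL_2(\F_p)$. Then
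\begin{equation}\label{four}
|A^4|\geq c\min\left(|A|^{\frac32},\,p^3\right),
\end{equation}
and this is false if $\frac32$ is replaced by any larger number. If $|A|\leq p^2$, then also
\begin{equation}\label{three}
|A^3|\geq c|A|^{\frac{11}{8}}.
\end{equation}
\end{theorem}

In fact one of the four factors in (\ref{four}) can be a single element: we find $g\in A\cup\{1\}$ for which $AgAA$ is already this large. The proof works over any field of characteristic other than two; see Theorem \ref{general}.

Helfgott's argument used the sum-product theorem of Bourgain, Katz and Tao \cite{BKT} and gave no value of $\delta$. Kowalski \cite{K} obtained the first explicit value. The best result known to us is that of Rudnev and Shkredov \cite{RS}, who showed that one can take $\delta=\frac1{20}$, the alternative being $A^3=\SL_2(\F_p)$. Upper bounds for $\delta$ were studied by Button and Roney-Dougal \cite{BR}. The example that shows (\ref{four}) to be sharp is a variant of their sets consisting of a subgroup and two further elements.

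Incidence theory over $\F_p$ also began with \cite{BKT}, but has since advanced much further. Helfgott and Rudnev \cite{HR} gave an explicit incidence bound and an explicit analogue, for Cartesian products, of Beck's theorem \cite{Be} on the number of lines spanned by a planar set. Rudnev \cite{R} proved a sharp bound for points and planes, from which Stevens and de Zeeuw \cite{SZ} derived much stronger planar bounds. Recently Lewko \cite{L} and, independently, Miao and Xie \cite{MX} proved the Szemer\'edi--Trotter estimate over $\F_p$.

We turn these incidence theorems into growth. The group $\SL_2/\{\pm1\}$ sits inside the projective space $\PP^3$ of $2\times2$ matrices. Cosets of centralisers are lines there, and the trace of $x^{-1}y$ plays the role of a distance between $x$ and $y$. The point-plane bound shows that $A$ determines at least $c|A|^{1/2}$ distances, so $A^2$ meets that many conjugacy classes. Conjugating by $A$ gives $c|A|$ elements in each class, provided that the relevant lines contain few points of $A$. This is guaranteed by the following theorem of Beck type.

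Call a set of $n$ points of $\PP^3$ \emph{$\varepsilon$-spread} if no line contains more than $\varepsilon\sqrt n$ of them and no plane more than $\varepsilon n$. In characteristic zero we put $p=\infty$.

\begin{theorem}\label{beck}
There are absolute constants $c_0,K_0>0$ with the following property. Let $F$ be a field of characteristic $p\neq2$, and let $Z\subset\PP^3(F)$ be an $\varepsilon$-spread set of $n\leq c_0p^2$ points, where $\varepsilon\leq1$. For $K\geq K_0$, the number of ordered pairs of distinct points of $Z$ which span a line with more than $K$ points of $Z$ is at most
\[
C\left(\varepsilon^{\frac12}+K^{-\frac1{12}}\right)n^2 .
\]
\end{theorem}

It is essential that $n$ may be as large as $c_0p^2$, since the sets that are extremal for (\ref{four}) have about $p^2$ elements. A projection to the plane would only reach $n\leq Cp$.

Several of our ingredients have a history. Counting a product set one conjugacy class at a time goes back to \cite{H}. The use of the point-plane bound to count isosceles triples is from \cite{R}. Incidence bounds were applied to growth of projective maps by Elekes and Kir\'aly \cite{EK}, and to growth in the affine group, with cosets viewed as lines, in \cite{RS} and \cite{PRRW}. Unlike earlier proofs of growth in $\SL_2(\F_p)$, ours uses no pivot argument and no inequality of Pl\"unnecke--Ruzsa type.

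The argument can be iterated, with the following consequence.

\begin{theorem}\label{diam}
Let $A$ generate $\SL_2(\F_p)$. Every element of the group is a product of at most
\[
C\left(\frac{\log p}{\log|A|}\right)^{\gamma}
\]
elements of $A\cup A^{-1}$, where $\gamma=\log2/\log\frac54=3.106\ldots$
\end{theorem}

Iterating the bound of \cite{RS} gives an exponent greater than $22$. The conjectured exponent is $1$.

\begin{remark}
We do not determine the best exponent for triple products; for $|A|\leq p^2$ it lies between $\frac{11}8$ and $\frac32$. The sets that show (\ref{four}) to be sharp have $p^{2-o(1)}$ elements, and much smaller sets may well grow faster.
\end{remark}

\section{Background in incidence geometry}

We write $U\ll V$ or $V\gg U$ for $U\leq CV$. Throughout, $F$ is a field of characteristic $p\neq 2$. Extending $F$ affects none of our statements, so we take it to be algebraically closed. The number of incidences between two families is denoted by $I(\cdot,\cdot)$.

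We use two external results. The first is Rudnev's theorem \cite[Theorem 3]{R}, in its dual form.

\begin{lemma}\label{rudnev}
There is an absolute $c_0\in(0,1]$ such that the following holds. Let $P$ be a set of $n\leq c_0p^2$ points of $\PP^3(F)$, at most $k$ of which are collinear, and let $\Pi$ be a finite set of at least $n$ planes. Then $I(P,\Pi)\ll(\sqrt n+k)|\Pi|$.
\end{lemma}

We can always add planes to $\Pi$. So if $k\leq\sqrt n$, then for every finite set of planes
\begin{equation}\label{pp}
I(P,\Pi)\leq C_0\sqrt n\,(|\Pi|+n),
\end{equation}
with $C_0\geq 1$ absolute. The second result is Lewko's \cite[Theorem 1]{L}.

\begin{lemma}\label{lewko}
In a plane over $F$, the number of incidences between $s$ points and $l$ lines is at most $3(sl)^{2/3}+s+l+2sl/p$.
\end{lemma}

Apply this to the $l$ lines that contain at least $k$ of the $s$ points. If $k\geq\max(4,8s/p)$, the last two terms add up to at most $kl/2$, and we obtain
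\begin{equation}\label{rich}
l\ll\frac{s^2}{k^3}+\frac sk .
\end{equation}

Next we describe the geometry of $G=\SL_2(F)$. Let $M$ be the space of $2\times2$ matrices over $F$, and write $[x]\in\PP^3=\PP(M)$ for the class of a non-zero $x\in M$. Let $\bar x$ be the adjugate of $x$. The form
\[
\langle x,y\rangle=\tr(\bar xy)=\det(x+y)-\det x-\det y
\]
is symmetric and non-degenerate, and it equals $\tr(x^{-1}y)$ when $x\in G$. Left and right multiplications by elements of $G$ preserve lines and planes.

When we count the points of a set $A\subset G$ on a line or a plane, we count them in $\PP^3$, so that $x$ and $-x$ count once. A set $X\subset G$ is \emph{reduced} if $X\cap(-X)=\emptyset$; we then identify it with its image in $\PP^3$.

If $u\in M$ is not scalar, its centraliser in $M$ is $F[u]=F+Fu$. By an \emph{algebra} we shall always mean a subspace of this form. The elements of an algebra $R$ have one or two common eigenlines. These form a set $\Omega(R)\subset\PP^1(F)$, which determines $R$. Two distinct algebras have only the scalars in common.

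If $x,y\in G$ and $[x]\neq[y]$, the line through $x$ and $y$ is $\ell=xR$, where $R=F[x^{-1}y]$. We call $R$ the \emph{right algebra} of $\ell$ and $xRx^{-1}$ its \emph{left algebra}; both depend only on $\ell$. For fixed $R$, the lines $xR$ partition $G$. The inverses of the elements of $G$ on $\ell$ lie on the line $Rx^{-1}$, whose right algebra is the left algebra of $\ell$.

Finally, every plane is $h^\perp=\{x:\langle h,x\rangle=0\}$ for some $h\neq0$. For $z,z'\in\PP^1(F)$, the elements $x\in G$ with $xz=z'$ are those lying on a certain plane $\Pi(z,z')$. These are exactly the planes $h^\perp$ with $\det h=0$, as one sees by writing $\bar h$ as a column times a row.

\section{Proof of Theorem \ref{beck}}

We take $c_0$ from Lemma \ref{rudnev}, and $K_0=16C_0$. Call a line \emph{rich} if it has more than $K$ points of $Z$, and let $\theta n^2$ be the number of ordered pairs spanning rich lines. A \emph{corner} is an ordered non-collinear triple $(x,y,z)$ of points of $Z$ such that both $xy$ and $xz$ are rich.

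By Cauchy--Schwarz there are at least $\theta^2n^3$ triples for which $xy$ and $xz$ are rich. At most $\varepsilon n^{5/2}$ of them are collinear. Hence there are at least $(\theta^2-\varepsilon)n^3$ corners. We bound their number from above by sorting them according to the plane that they span.

\medskip
\emph{Planes with at least $2C_0\sqrt n$ points.} Let $N_s$ be the number of planes spanned by $Z$ which contain at least $s$ of its points. By (\ref{pp}),
\[
N_s\leq2C_0n^{3/2}/s\qquad\text{for }s\geq2C_0\sqrt n .
\]
Put $s_0=2\varepsilon^{1/2}n^{3/4}$. We claim that $N_s\leq2n/s$ for $s_0\leq s\leq n$. If not, take $t=\lfloor2n/s\rfloor+1\leq3n/s$ of these planes. Any two of them share at most $\varepsilon\sqrt n\leq s^2/(4n)$ points, so their union contains at least
\[
ts-\frac{t^2}2\cdot\frac{s^2}{4n}\geq\frac58\,ts>n
\]
points of $Z$, which is absurd.

No plane has more than $\varepsilon n$ points. Summing $s^3N_s$ over dyadic values of $s$, we see that the number of triples in the planes under consideration is
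\[
\ll n^{3/2}s_0^2+n(\varepsilon n)^2\ll\varepsilon n^3 .
\]

\medskip
\emph{Planes with $s<2C_0\sqrt n$ points.} Here $s\leq2C_0p$, so (\ref{rich}) holds in the plane for all $k\geq K$. Put $\delta=K^{-1/6}$, and let $T$ be the number of ordered non-collinear triples of points of $Z$ in the plane. We claim that the plane contains $\ll\delta T$ corners.

We may assume that it contains a corner, so that $s>K$. Let $\ell_0$ be a line of the plane with the largest number of points, and let $s'$ be the number of points off $\ell_0$. Every line misses at least $s'$ points, so
\[
T\geq s(s-1)s'\gg s^2s'.
\]
There are two cases.

Case (i): $s'\leq\delta s$. At most $3ss'^2$ triples have two or more points off $\ell_0$. Any other corner has exactly one point $w$ off $\ell_0$, and $w$ is joined by a rich line to one of the other two points. Every rich line through $w$ contains a second point off $\ell_0$, so there are at most $s'$ such lines, and each meets $\ell_0$ once. Altogether the number of corners is $\ll ss'^2\ll\delta T$.

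Case (ii): $s'>\delta s$. Now $T\gg\delta s^3$. By (\ref{rich}) and dyadic summation, the number of pairs on rich lines with at most $\delta^2s$ points is $\ll s^2/K+\delta^2s^2\ll\delta^2s^2$. So $\ll\delta^2s^3$ corners use such a line.

In any other corner $(x,y,z)$, the point $x$ is the intersection of two lines with more than $k=\max(K,\delta^2s)$ points each. By (\ref{rich}), the number of these lines is
\[
\ll\delta^{-4}K^{-1}+\delta^{-2}\ll\delta^{-2}.
\]
There are therefore $\ll\delta^{-4}$ choices for $x$, and $\ll\delta^{-4}s^2$ such corners. Since $s>K=\delta^{-6}$, this is again $\ll\delta^2s^3\ll\delta T$. The claim follows.

\medskip
A non-collinear triple lies in only one plane, so the numbers $T$ add up to at most $n^3$. We conclude that $\theta^2\ll\varepsilon+K^{-1/6}$, which proves Theorem \ref{beck}. $\Box$

\section{Proof of Theorem \ref{growth}}

We prove the following more precise statement.

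\begin{theorem}\label{general}
Let $F$ be a field of characteristic $p\neq2$ and let $A\subset\SL_2(F)$ be finite and symmetric. Suppose that no set of one or two points of $\PP^1(\overline F)$ is invariant under all elements of $A$. Put $m=\min(|A|,p^2)$. Then at least one of the following holds:
\begin{enumerate}
\item[(i)] $|A^3|\gg m^{3/2}$;
\item[(ii)] $|A^2|\gg m^{5/4}$, $\;|A^3|\gg m^{11/8}$, and $|AgAA|\gg m^{3/2}$ for some $g\in A$.
\end{enumerate}
\end{theorem}

For odd $p$, a generating set of $\SL_2(\F_p)$ satisfies the hypothesis. Indeed, the two elementary unipotent matrices have odd order, so they would fix each point of an invariant set of at most two points, and they have no common fixed point. Since $|A^4|\geq|A^3|$, Theorem \ref{general} implies (\ref{four}) and (\ref{three}); the case $p=2$ is absorbed by the constant.

Until the end of \S\ref{conclusion}, $A$ is as in Theorem \ref{general} and $F=\overline F$.

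\subsection{Sets with many points on lines or planes}

These sets will lead to alternative (i). No incidence theorem is needed for them.

\begin{lemma}\label{line}
Suppose that a line $\ell$ with right algebra $R$ contains $k\geq2$ points of $A$. If $b\in G$ and $bRb^{-1}\neq R$, then the products $aba'^{-1}$, with $a,a'\in A\cap\ell$, take at least $k^2$ values. In particular $|A^3|\geq k^2$.
\end{lemma}

\begin{proof}
If $a_1ba_1'^{-1}=a_2ba_2'^{-1}$, then $a_2^{-1}a_1=b(a_2'^{-1}a_1')b^{-1}$ lies in $R\cap bRb^{-1}$ and so is scalar. Thus $[a_1]=[a_2]$ and $[a_1']=[a_2']$. For the last assertion, choose $b\in A$ that does not preserve $\Omega(R)$.
\end{proof}

\begin{lemma}\label{plane}
If a plane contains $s$ points of $A$, then $|A^3|\gg s^{3/2}$.
\end{lemma}

\begin{proof}
Let $X\subset A$ be a reduced set of $s$ points on the plane $h^\perp$. We may assume that $s\geq4$ and, by Lemma \ref{line}, that every line contains fewer than $s/2$ of them.

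Suppose first that $\det h\neq0$. Take distinct $x,y\in X$ and put $u=x^{-1}y$. The line $xF[u]$ through $x$ and $y$ lies in $h^\perp$. It is stable under right multiplication by $u$, and $\langle h,vu\rangle=\langle h\bar u,v\rangle$ for all $v\in M$, so it also lies in $(h\bar u)^\perp$. These two planes are distinct, because $h$ is invertible and $u$ is not scalar. Hence $u$ determines the line through $x$ and $y$.

A line with $k\geq2$ points of $X$ gives at least $k-1\geq k/2$ different quotients. Therefore
\[
|A^2|\geq\frac12\sum_{x\in X}t(x),
\]
where $t(x)$ is the number of lines joining $x$ to other points of $X$. If $x\neq x'$, a point off the line $xx'$ is determined by the lines joining it to $x$ and to $x'$, so $t(x)t(x')\geq s/2$. Thus $t(x)\geq\sqrt{s/2}$ for all $x$ but at most one, and $|A^3|\geq|A^2|\gg s^{3/2}$.

Suppose now that $\det h=0$, so that the plane is some $\Pi(z,z')$. Choose $g,g'\in A$ with $w=gz\neq z$ and $w'=g'z'\neq z'$. For $a,b\in X$, the product $agb^{-1}$ sends $z'$ to $aw$. Picking one $a$ for each value of $aw$ and letting $b$ vary, we get $|A^3|\geq s|Xw|$. Similarly $a^{-1}g'b$ sends $z$ to $a^{-1}w'$, so $|A^3|\geq s|X^{-1}w'|$.

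The elements $a\in X$ with $aw=w'$ lie on the line $\Pi(z,z')\cap\Pi(w,w')$, so there are fewer than $s/2$ of them. Any other $a\in X$ sends the three distinct points $z,w,a^{-1}w'$ to $z',aw,w'$, and so is determined by the pair $(aw,a^{-1}w')$. Hence $|Xw|\,|X^{-1}w'|\geq s/2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lines}
Let $k\geq8$, and let $\mathcal L$ be the set of lines containing at least $k$ points of $A$. Either $|A^3|\gg k^3$, or all lines of $\mathcal L$ lie in a union of $36$ planes.
\end{lemma}

\begin{proof}
Let $\ell_1=x_1R$ be a line of $\mathcal L$, and write $R=F[u]$ with $\tr u=0$. The function
\[
\phi(y)=\tr(uyuy^{-1})
\]
on invertible matrices is unchanged when $y$ is multiplied on either side by an invertible element of $R$. So if $a,a'\in A\cap\ell_1$, the product $y=aba'^{-1}$ determines $\phi(b)=\phi(x_1^{-1}yx_1)$.

If $bRb^{-1}=R$, then $bub^{-1}$ is a multiple of $u$, and is $\pm u$ unless $u$ is nilpotent. In either case $\phi(b)=\pm\tr(u^2)$. Applying Lemma \ref{line} to one $b\in A$ for each other value of $\phi$, we get
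\[
|A^3|\geq k^2\left(|\phi(A)|-2\right).
\]
On a line $\ell\in\mathcal L$, the function $\phi(y)=\tr(uyu\bar y)/\det y$ is a ratio of two binary quadratic forms. If it is not constant there, then $|\phi(A)|\geq k/2$ and $|A^3|\geq k^3/4$. We may therefore assume that $\phi$ is constant on $\ell$ for all $\ell_1,\ell\in\mathcal L$.

Write $\ell=Lx$, where $L$ is the left algebra of $\ell$, and put $v=xux^{-1}$. Then $\tr(utvt^{-1})$ is the same for all invertible $t\in L$. In a suitable basis, $L$ contains either all $t=\left(\begin{smallmatrix}\lambda&0\\0&1\end{smallmatrix}\right)$ or all $t=\left(\begin{smallmatrix}1&\lambda\\0&1\end{smallmatrix}\right)$. In these two cases $\tr(utvt^{-1})$ equals, respectively,
\[
2u_{11}v_{11}+\lambda u_{21}v_{12}+\lambda^{-1}u_{12}v_{21}
\]
and
\[
\tr(uv)+2\lambda(u_{11}v_{21}-u_{21}v_{11})-\lambda^2u_{21}v_{21}.
\]
The first expression is constant only if $u\in L$, or $v\in L$, or $u$ and $v$ are both upper or both lower triangular. The second is constant only if $u\in L$, or $v\in L$, or both are upper triangular.

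If $u\in L$ or $v\in L$, then $R$ is the left or the right algebra of $\ell$. Otherwise $u$, $v$ and $L$ have a common eigenline $z'$. Then $z=x^{-1}z'$ is an eigenline of $u$, and $\ell\subset\Pi(z,z')$ with $z,z'\in\Omega(R)$.

Suppose that the lines of $\mathcal L$ have at least three different right algebras. Choose three, and let $\Omega$ be the set of their eigenlines. For any $\ell\in\mathcal L$, one of the three is neither the left nor the right algebra of $\ell$. Hence $\ell\subset\Pi(z,z')$ for some $z,z'\in\Omega$.

If there are at most two right algebras, let $\Omega$ again be the set of their eigenlines. Since $A$ is symmetric, the left algebra of each $\ell=xR'\in\mathcal L$ is also among them. So $\ell\subset\Pi(z,xz)$ for $z\in\Omega(R')$, and $z,xz\in\Omega$. In both cases $|\Omega|\leq6$.
\end{proof}

\subsection{Spread sets}\label{spread}

In this subsection $X$ and $X'$ are reduced $\varepsilon$-spread subsets of $G$, with $\varepsilon\leq\frac12$ and
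\[
|X|=|X'|=n\leq c_0p^2/2 .
\]
We begin by counting isosceles triples.

\begin{lemma}\label{iso}
The number of triples $(x,x',y)\in X\times X\times X'$ with $\langle x,y\rangle=\langle x',y\rangle$ is $\ll n^{5/2}$.
\end{lemma}

\begin{proof}
The triples with $x=x'$ or $[x]=[y]$ number at most $2n^2$. For the others put $d=x'-x$, so that $y\in d^\perp$. We have
\begin{equation}\label{quad}
\det(x+td)=1+t\langle x,d\rangle+t^2\det d .
\end{equation}

Suppose that $\det d\neq0$. By (\ref{quad}), $x'$ is determined by $x$ and $[d]$. So each plane $d^\perp$ arises from at most $n$ pairs $(x,x')$. Let $\Pi_j$ be the set of planes which arise from at least $j$ pairs, so that $\sum_j|\Pi_j|\leq n^2$. By (\ref{pp}), the number of triples of this kind is at most
\[
\sum_{j=1}^nI(X',\Pi_j)\leq C_0\sqrt n\sum_{j=1}^n(|\Pi_j|+n)\leq2C_0n^{5/2}.
\]

Suppose that $\det d=0$. Setting $t=1$ in (\ref{quad}) gives $\langle x,d\rangle=0$. Thus $d$ is an isotropic vector in the two-dimensional space $x^\perp\cap y^\perp$. This space is not totally isotropic; otherwise it would equal its own orthogonal complement, which contains the non-isotropic vector $x$. So, given $x$ and $y$, there are at most two choices for $[d]$. The point $x'$ lies on the line through $[x]$ and $[d]$, which has at most $\sqrt n$ points of $X$. This gives at most $2n^{5/2}$ triples.
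\end{proof}

Let $K\geq K_0$. Say that a pair $(x,y)\in X\times G$ is \emph{good} if
\begin{enumerate}
\item[(a)] $[x]\neq[y]$, and the line through $x$ and $y$ has at most $K$ points of $X$;
\item[(b)] at most $K\sqrt n$ elements $x'\in X$ satisfy $\langle x',y\rangle=\langle x,y\rangle$.
\end{enumerate}

Let us count the pairs in $X\times X'$ that are not good. The image of $X\cup X'$ in $\PP^3$ is $2\varepsilon$-spread and has at most $c_0p^2$ points. There are at most $n\leq\varepsilon n^2$ pairs with $[x]=[y]$. So, by Theorem \ref{beck}, condition (a) fails for $\ll(\varepsilon^{1/2}+K^{-1/12})n^2$ pairs. By Lemma \ref{iso}, condition (b) fails for $\ll n^2/K$ pairs.

We now fix absolute constants $\varepsilon\leq\frac1{36}$ and $K$ such that, for all $X$ and $X'$ as above,
\begin{equation}\label{good}
\text{at most $n^2/100$ pairs in $X\times X'$ are not good.}
\end{equation}
Call $y\in G$ a \emph{good centre} if $(x,y)$ is good for at least half of the $x\in X$. By (\ref{good}),
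\begin{equation}\label{centre}
\text{at most $n/50$ elements of $X'$ are not good centres.}
\end{equation}

\begin{lemma}\label{conj}
There is $y\in X$ such that $|Xy^{-1}XX^{-1}|\gg n^{3/2}$.
\end{lemma}

\begin{proof}
For an algebra $R$, let $N(R)$ be the number of lines $xR$ with $x\in X$. If $R=F[u]$, then $aua^{-1}=a'ua'^{-1}$ exactly when $aR=a'R$. So the conjugates $aua^{-1}$, $a\in X$, take $N(R)$ values.

Call $R$ \emph{thin} if $N(R)\leq n/(10K)$. For thin $R$, Cauchy--Schwarz shows that the lines $xR$ carry at least $n^2/N(R)-n\geq9Kn$ ordered pairs of distinct points of $X$. Each pair spans only one line, so there are at most $n/(9K)$ thin algebras. By (a), the number of good pairs in $X\times X$ whose line has a thin right algebra is at most
\[
\frac n{9K}\cdot\frac n{10K}\cdot K^2=\frac{n^2}{90}.
\]

By (\ref{good}) with $X'=X$, there is therefore some $y\in X$ such that, for at least $n/2$ elements $x\in X$, the pair $(x,y)$ is good and $F[y^{-1}x]$ is not thin. By (b), the corresponding elements $u=y^{-1}x$ have at least $\sqrt n/(2K)$ different traces. Choose one $u$ for each trace. Each has more than $n/(10K)$ conjugates $aua^{-1}$ with $a\in X$, and elements with different traces have no conjugate in common.
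\end{proof}

For shorter products we use the fact that $x^{-1}y$ and $yx^{-1}$ are conjugate.

\begin{lemma}\label{swap}
Let $Y\subset G$ be finite and non-empty, and let $E\subset X\times Y$ consist of good pairs. Let $S$ be the set of all elements $x^{-1}y$ and $yx^{-1}$ with $(x,y)\in E$. Then
\[
|S|\geq\frac{|E|}{Kn^{1/4}|Y|^{1/2}} .
\]
\end{lemma}

\begin{proof}
Let $e_\tau$ be the number of pairs in $E$ with $\langle x,y\rangle=\tau$, and let $s_\tau$ be the number of elements of $S$ of trace $\tau$. By (b), $e_\tau\leq K\sqrt n\,|Y|$.

Send $(x,y)\in E$ to $(u,v)=(x^{-1}y,yx^{-1})$, so that $v=xux^{-1}$. If $(x',y')$ has the same image, then $x^{-1}x'$ commutes with $u$. Hence $x'$ lies on $xF[u]$, the line through $x$ and $y$, and $y'=x'u$. By (a), our map is at most $K$-to-one. As $u$ and $v$ both have trace $\langle x,y\rangle$, we get $s_\tau^2\geq e_\tau/K$, and so
\[
s_\tau\geq\frac{e_\tau}{Kn^{1/4}|Y|^{1/2}} .
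\]
Now sum over $\tau$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{general}}\label{conclusion}

We may assume that $m$ exceeds a large absolute constant, since otherwise (i) is trivial. Choose a reduced set $X_0\subset A$ with $n_0=\lfloor c_0m/2\rfloor$ elements, and put $k=\varepsilon\sqrt{n_0}/2\geq8$.

If some plane contains at least $\varepsilon n_0/2$ points of $A$, then (i) follows from Lemma \ref{plane}. Assume that there is no such plane. By Lemma \ref{lines}, either (i) holds, or the lines with at least $k$ points of $A$ together contain at most $36\cdot\varepsilon n_0/2\leq n_0/2$ points of $X_0$. In the latter case we delete these points. What remains is a reduced $\varepsilon$-spread set $X\subset A$ of size $n$, where $n_0/2\leq n\leq c_0p^2/2$. In particular $n\gg m$, and \S\ref{spread} applies to $X$.

Lemma \ref{conj} gives $|AgAA|\gg m^{3/2}$, with $g=y^{-1}\in A$.

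Next let $E$ be the set of good pairs $(x,y)\in X\times X$ for which both $x^{-1}y$ and $yx^{-1}$ are good centres. For each $x\in X$ the sets $x^{-1}X$ and $Xx^{-1}$ are reduced and $\varepsilon$-spread. So (\ref{good}) and (\ref{centre}) give
\[
|E|\geq\left(1-\tfrac1{100}-\tfrac2{50}\right)n^2 .
\]
Lemma \ref{swap}, with $Y=X$, produces a set $Y_1\subset A^2$ which consists of good centres and has $|Y_1|\gg n^{5/4}$. In particular $|A^2|\gg m^{5/4}$.

Finally, apply Lemma \ref{swap} to the set of all good pairs in $X\times Y_1$. There are at least $n|Y_1|/2$ of them, and the resulting set $S$ lies in $A^3$. Therefore
\[
|A^3|\gg n^{3/4}|Y_1|^{1/2}\gg m^{11/8}.
\]
Thus (ii) holds, and Theorem \ref{general} is proved. $\Box$

\subsection{Sharpness}

Let $p$ be large, let $\rho$ be a primitive root modulo $p$, and let $1\leq s\leq p/20$ be an integer. Put
\[
H_j=\left\{\begin{pmatrix}t&x\\0&t^{-1}\end{pmatrix}:\ t=\pm\rho^i,\ |i|\leq js,\ x\in\F_p\right\},\qquad
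w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
The set $A=H_1\cup\{w,w^{-1}\}$ is symmetric, generates $\SL_2(\F_p)$, and satisfies $sp\ll|A|\ll sp$.

A word of length four in $A$ has at most two maximal blocks of letters from $H_1$. Since $w^2=-1$, the set $A^4$ lies in the union of the eight sets
\[
w^{i}H_4w^{j}H_4w^{k},\qquad i,j,k\in\{0,1\}.
\]
We have $H_4H_4\subset H_8$. As $w$ normalises the diagonal subgroup, we also have $H_4wH_4\subset H_8wU$, where $U$ is the group of upper unipotent matrices. Hence $|A^4|\ll sp^2$.

Take $s=\lfloor p/\log p\rfloor$. Then $|A|\gg p^2/\log p$ and $|A^4|\ll p^3/\log p$. For any fixed $\theta>\frac32$ and large $p$, we have $\min(|A|^\theta,p^3)=p^3$, so (\ref{four}) fails with the exponent $\theta$. The same example shows that $|A^4|\gg p^3$ cannot be guaranteed for sets of size $o(p^2)$.

This completes the proof of Theorem \ref{growth}. $\Box$

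\section{Proof of Theorem \ref{diam}}

We may assume that $p$ is odd, and that $A$ is symmetric and contains the identity. Let $c\leq1$ be a constant for which all the inequalities of Theorem \ref{general} hold, and put
\[
f(k)=\log\left(c^4|A^k|\right).
\]
If $|A^k|\leq p^2$, then Theorem \ref{general}, applied to $A^k$, gives
\begin{equation}\label{step}
f(2k)\geq\tfrac54f(k)\qquad\text{or}\qquad f(3k)\geq\tfrac32f(k).
\end{equation}

Let $k_0=\lceil c^{-8}\rceil$, and suppose that $|A^{k_0}|\leq p^2$. The sets $A^k$ increase strictly until they fill the group, so $|A^{k_0}|\geq k_0$. Consequently
\[
f(k_0)\geq\tfrac12\log|A^{k_0}|\geq\tfrac12\log|A|>0 .
\]
As long as $|A^{k_i}|\leq p^2$, let $k_{i+1}$ be $2k_i$ or $3k_i$, according to which inequality in (\ref{step}) holds. Since $(\frac54)^\gamma=2$ and $(\frac32)^\gamma>3$, the ratio $k_i/f(k_i)^\gamma$ does not increase. The last $k_i$ with $|A^{k_i}|\leq p^2$ has $f(k_i)\leq2\log p$, and so
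\[
k_i\leq k_0\left(\frac{4\log p}{\log|A|}\right)^{\gamma}.
\]
Thus $|A^k|>p^2$ for some $k\ll(\log p/\log|A|)^\gamma$. This is also true, with $k=k_0$, if $|A^{k_0}|>p^2$.

By (\ref{four}), the set $S=A^{4k}$ has $\gg p^3$ elements. Let $g_0,g_1,\ldots$ be a geodesic in the Cayley graph of $S$. The sets $g_0S,g_3S,g_6S,\ldots$ are disjoint, so the geodesic has length at most $3|\SL_2(\F_p)|/|S|\ll1$. Hence a bounded power of $S$ is the whole group, and Theorem \ref{diam} follows. $\Box$

\begin{thebibliography}{PRRW}

\bibitem[Be]{Be} J. Beck, \emph{On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H{o}s in combinatorial geometry}, Combinatorica 3 (1983), 281--297.

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. 167 (2008), 625--642.

\bibitem[BKT]{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. 14 (2004), 27--57.

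\bibitem[BGT]{BGT} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011), 774--819.

\bibitem[BR]{BR} J. Button and C. M. Roney-Dougal, \emph{An explicit upper bound for the Helfgott delta in $\SL(2,p)$}, J. Algebra 421 (2015), 493--511.

\bibitem[EK]{EK} G. Elekes and Z. Kir\'aly, \emph{On the combinatorics of projective mappings}, J. Algebraic Combin. 14 (2001), 183--197.

\bibitem[H]{H} H. A. Helfgott, \emph{Growth and generation in $\SL_2(\mathbb Z/p\mathbb Z)$}, Ann. of Math. 167 (2008), 601--623.

\bibitem[HR]{HR} H. A. Helfgott and M. Rudnev, \emph{An explicit incidence theorem in $\F_p$}, Mathematika 57 (2011), 135--145.

\bibitem[K]{K} E. Kowalski, \emph{Explicit growth and expansion for $\SL_2$}, Int. Math. Res. Not. (2013), no. 24, 5645--5708.

\bibitem[L]{L} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023 (2026).

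\bibitem[MX]{MX} C. Miao and R. Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190 (2026).

\bibitem[PRRW]{PRRW} G. Petridis, O. Roche-Newton, M. Rudnev and A. Warren, \emph{An energy bound in the affine group}, Int. Math. Res. Not. (2022), no. 2, 1154--1172.

\bibitem[PS]{PS} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016), 95--146.

\bibitem[R]{R} M. Rudnev, \emph{On the number of incidences between points and planes in three dimensions}, Combinatorica 38 (2018), 219--254.

\bibitem[RS]{RS} M. Rudnev and I. D. Shkredov, \emph{On the growth rate in $\SL_2(\F_p)$, the affine group and sum-product type implications}, Mathematika 68 (2022), 738--783.

\bibitem[SZ]{SZ} S. Stevens and F. de Zeeuw, \emph{An improved point-line incidence bound over arbitrary fields}, Bull. Lond. Math. Soc. 49 (2017), 842--858.

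\end{thebibliography}

\end{document}
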